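\documentclass{article}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\newtheorem{innermain}{Theorem}
\newenvironment{mainthm}[1]{\renewcommand\theinnermain{#1}\innermain}{\endinnermain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Ray}{\mathcal{R}}
\newcommand{\lip}{\mathsf{lip}}

\title{Dimension-free eigenvalue ratios on spaces with lower Ricci bounds and applications}
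\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that consecutive positive eigenvalues of the Laplacian on an $\RCD(0,\infty)$ space with discrete spectrum satisfy $\lambda_{k+1}\leq 4\lambda_k$. This answers, with the optimal constant, a question going back to Funano and Shioya. It applies in particular to closed manifolds with non-negative Ricci curvature and to convex domains. We then show that $\lambda_k\leq C(k/l)^2\lambda_l$ for all $k\geq l\geq1$, with a universal constant $C$, and we obtain the corresponding linear bound for the multi-way isoperimetric constants. Curvature is used only through the gradient estimates for the heat flow.
\end{abstract}

\tableofcontents

\section*{Introduction}

Since the work of Payne, P\'olya and Weinberger \cite{PPW}, it has been known that the ratio of two consecutive Dirichlet eigenvalues of a Euclidean domain is bounded independently of the domain. Nothing similar holds for Neumann eigenvalues or for closed manifolds, because a thin neck makes one eigenvalue small and leaves the next one large. Convexity and non-negative Ricci curvature rule out such necks. The usual ways of quantifying this rely on volume comparison, and they give constants which degenerate with the dimension.

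The natural setting for dimension-free estimates is that of $\RCD(K,\infty)$ spaces, where the Ricci curvature is bounded below by $K$ in a synthetic sense and the dimension is unrestricted. Examples are closed weighted manifolds $(M,g,e^{-V}\mathsf{vol})$ with $\mathsf{Ric}+\mathsf{Hess}\,V\geq K$ and, for $K=0$, convex bodies with the Neumann Laplacian. All spaces in this paper have total mass one and more than one point. When the spectrum of $-\Delta$ is discrete, as it is in these examples, we list it with multiplicity as $0=\lambda_0<\lambda_1\leq\lambda_2\leq\dots$

For closed weighted manifolds with $K=0$, Funano and Shioya \cite{FS} proved that $\lambda_k\leq C_k\lambda_1$, with $C_k$ independent of the dimension. Funano \cite{F13} obtained $C_k=e^{Ck}$, and Liu \cite{Liu} reached the optimal order $C_k=Ck^2$ (see \cite{DDMT} for $\RCD$ spaces). A question raised in these works is whether
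\[
\lambda_{k+1}\leq C\lambda_k
\]
holds with a constant depending neither on the dimension nor on $k$. Our first result gives a positive answer and identifies the best constant.

\begin{mainthm}{1}\label{T1}
Let $(\X,\sd,\m)$ be an $\RCD(K,\infty)$ space with discrete spectrum. Then, for every $k\geq1$,
\[
\lambda_{k+1}\leq 4\lambda_k-\tfrac32K.
\]
If $K=0$ and equality holds, then $\lambda_kf^2+|\nabla f|^2$ is constant for every eigenfunction $f$ with eigenvalue $\lambda_k$.
\end{mainthm}

\begin{corollary*}
The inequality $\lambda_{k+1}\leq4\lambda_k$ holds for every $k\geq1$ on closed connected weighted manifolds with $\mathsf{Ric}+\mathsf{Hess}\,V\geq0$, and for the Neumann eigenvalues of bounded convex domains. In both classes the constant $4$ is attained in every dimension.
\end{corollary*}

For convex domains in $\R^n$, a bound independent of $k$ but growing with $n$ was proved in \cite{F24}. The constant $4$ has appeared before in three special situations. In dimension one it goes back to Ashbaugh and Benguria \cite{AB89}. Bonifacio and Hinterbichler \cite{BH19} obtained it for closed Ricci-flat manifolds with non-negative Lichnerowicz Laplacian (see also \cite{BH20} for Einstein manifolds). Finally, the case $k=1$ for planar convex domains is a conjecture discussed in \cite{AB93,AH}. To the best of our recollection, the bounds $\lambda_2\leq4\lambda_1$ and $\lambda_3\leq9\lambda_1$ for convex domains were recently announced by Tang and Zhang \cite{TZ}. We have not been able to consult that preprint, and we claim no priority for the inequality with $k=1$ on convex domains.

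Iterating Theorem \ref{T1} gives a bound on $\lambda_k/\lambda_l$ which is exponential in $k-l$. The second result gives the correct order for every pair of indices.

\begin{mainthm}{2}\label{T2}
There is a universal constant $C$ such that, on every $\RCD(0,\infty)$ space with discrete spectrum,
\[
\lambda_k\leq C\Big(\frac kl\Big)^2\lambda_l\qquad\text{for all }k\geq l\geq1.
\]
\end{mainthm}

Liu's theorem is the case $l=1$. The exponent $2$ is optimal, as an interval shows. We do not determine the best value of $C$.

The works \cite{F13,Liu} also consider the ratios of the multi-way isoperimetric constants. Writing $\sP$ for the perimeter, we define these by
\[
h_k:=\inf\Big\{\max_{0\leq i\leq k}\frac{\sP(E_i)}{\m(E_i)}\ \Big|\ E_0,\dots,E_k\subset\X\text{ disjoint Borel sets of positive measure}\Big\}.
\]
Passing from $\lambda_k$ to $h_k$ through higher-order Cheeger inequalities costs a factor which is unbounded in $k$. A direct argument avoids this loss, and shows in particular that $h_{k+1}/h_k$ is universally bounded as well.

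\begin{mainthm}{3}\label{T3}
On every $\RCD(0,\infty)$ space with discrete spectrum,
\[
h_k\leq 2^{18}\,\frac kl\,h_l\qquad\text{for all }k\geq l\geq1.
\]
\end{mainthm}

One step in the proof of Theorem \ref{T1} resembles the way in which Cucinotta \cite{Cuc} treats the area functional. There, the contraction estimate $|\nabla P_tu|\leq e^{-Kt}P_t|\nabla u|$ for the heat flow is integrated against the weights that represent the area integrand as a supremum of affine functions. In this way a linear estimate controls a nonlinear functional of the gradient, and no second-order calculus is needed. We use the same estimate for the integrand $|\nabla f|^4$, whose optimal weight is a multiple of $|\nabla f|^3$. If $f$ is an eigenfunction, the flow only rescales it, and the term of first order in $t$ bounds the energy of $|\nabla f|^2$. For $K=0$ and eigenvalue $\lambda$, this bound becomes
\[
\int x(3x-4\lambda)(x-4\lambda)\,d\nu(x)\leq0,
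\]
where $\nu$ is the spectral measure of $f^2$. Hence the spectrum meets $[4\lambda/3,4\lambda]$. No orthogonality to the lower eigenfunctions is required, which is why the argument works for every $k$. The same cubic polynomial occurs in the sum rules of \cite{BH19}, where its sign comes from the Einstein equation and the assumption on the Lichnerowicz Laplacian. The spectral decomposition of $f^2$ is also central in \cite{Led12}.

For Theorems \ref{T2} and \ref{T3} we use the heat flow to regularize functions of bounded variation, as is also done in \cite{Cuc}. We work at the scale where the desired inequality is closest to failing. At that scale we find about $l$ disjoint regions, and we cut each of them into about $k/l$ slices. For eigenvalues, the slicing is the one of \cite{KLLOT,Liu}, and the regions come from the spectral embedding of \cite{LOT}. The additional ingredient is Proposition \ref{P|localization}, which produces these regions with no logarithmic loss whenever the eigenvalue counting function grows slowly.

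The Appendix contains the examples showing sharpness and the classification of the convex domains for which $\lambda_{k+1}=4\lambda_k$.

\section{Preliminaries}

Throughout, $(\X,\sd)$ is a complete separable metric space with more than one point, and $\m$ is a Borel probability measure with full support. We assume that $(\X,\sd,\m)$ is an $\RCD(K,\infty)$ space in the sense of \cite{AGS14}. We write $\|\cdot\|_p$ for the norm of $\sL^p(\X)$ and $|\nabla u|$ for the relaxed gradient of $u\in\W^{1,2}(\X)$. We set
\[
\En(u):=\int_\X|\nabla u|^2\,d\m,\qquad \Ray(u):=\frac{\En(u)}{\|u\|_2^2}.
\]

\subsection{The heat flow on \texorpdfstring{$\RCD$}{RCD} spaces}

The following facts can be found in \cite{AGS14}. The energy $\En$ is a strongly local Dirichlet form, whose carr\'e du champ $\nabla u\cdot\nabla v$ satisfies the Leibniz and chain rules. Only constants have zero energy, and bounded Lipschitz functions are dense in $\W^{1,2}(\X)$. The generator of $\En$ is the Laplacian $\Delta$, and the heat flow $P_t=e^{t\Delta}$ has a symmetric Markov kernel $p_t$. By the spectral theorem, for every $u\in\sL^2(\X)$,
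\begin{equation}\label{E|energy}
\En(u)=\lim_{t\downarrow0}\frac1{2t}\iint|u(x)-u(y)|^2p_t(x,y)\,d\m(x)\,d\m(y),
\end{equation}
and the limit is finite exactly when $u\in\W^{1,2}(\X)$. For maps with values in $\R^d$ we let $\En$ be the sum of the energies of the components. It follows from \eqref{E|energy} that
\begin{equation}\label{E|composition}
\En(T\circ F)\leq L^2\En(F)\qquad\text{if }F\in\W^{1,2}(\X)^l\text{ and }T:\R^l\to\R^d\text{ is $L$-Lipschitz}.
\end{equation}

The first estimate below is proved in \cite{Sav}. The second one can be found in \cite{AGS14,AGS15}.

\begin{proposition}
For every $t>0$ the following inequalities hold $\m$-a.e.:
\begin{align}
|\nabla P_tu|&\leq e^{-Kt}P_t|\nabla u| &&\text{for }u\in\W^{1,2}(\X),\label{E|contraction}\\
\Big(2\int_0^te^{2Ks}\,ds\Big)|\nabla P_tu|^2&\leq P_t(u^2) &&\text{for }u\in\sL^2(\X).\label{E|regularization}
\end{align}
\end{proposition}

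\subsection{Eigenvalues and sets of finite perimeter}

The spectrum is discrete if and only if the embedding $\W^{1,2}(\X)\subset\sL^2(\X)$ is compact. In this case we fix an orthonormal basis of real eigenfunctions $f_i$ with $-\Delta f_i=\lambda_if_i$, and we set
\[
\sN(s):=\#\{i\geq1:\lambda_i\leq s\}.
\]
We call two functions \emph{disjoint} if their product vanishes $\m$-a.e. By locality, disjoint Sobolev functions are orthogonal both in $\sL^2(\X)$ and for $\En$. The min-max principle then shows that
\begin{equation}\label{E|minmax}
1+\sN(s)\geq n\quad\text{if there are $n$ pairwise disjoint non-zero functions with }\Ray\leq s.
\end{equation}

Denoting by $\lip(u)$ the local Lipschitz constant of $u$, the perimeter of a Borel set $E$ is
\[
\sP(E):=\inf\Big\{\liminf_{n\to\infty}\int_\X\lip(u_n)\,d\m\ \Big|\ u_n:\X\to[0,1]\text{ Lipschitz},\ u_n\to1_E\text{ in }\sL^1(\X)\Big\}.
\]
It satisfies $\sP(E\setminus F)\leq\sP(E)+\sP(F)$. The total variation of $u\in\W^{1,2}(\X)$ is at most $\int|\nabla u|\,d\m$. Applying the coarea formula (see \cite{Mir,ADM}) to the truncations of $u$, we get
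\begin{equation}\label{E|coarea}
\int_\R\eta(s)\,\sP(\{u>s\})\,ds\leq\int_\X\eta(u)|\nabla u|\,d\m
\end{equation}
when $\eta$ is the indicator of an open interval, and therefore for every Borel function $\eta\geq0$.

The next lemma is known (see \cite{Led94,GH}). We include the proof in order to fix the constants.

\begin{lemma}\label{L|sets}
Let $K=0$, let $E\subset\X$ have finite perimeter and let $t>0$. Then
\[
|\nabla P_t1_E|\leq\frac1{\sqrt{2t}},\qquad\int_\X|\nabla P_t1_E|\,d\m\leq\sP(E),\qquad\|P_t1_E-1_E\|_1\leq\sqrt{2t}\,\sP(E).
\]
\end{lemma}
\begin{proof}
The first inequality follows from \eqref{E|regularization}. Let $u_n$ be a sequence as in the definition of perimeter, with $\int\lip(u_n)\,d\m\to\sP(E)$. Since $u_n\to1_E$ in $\sL^2(\X)$, we have $P_tu_n\to P_t1_E$ in $\W^{1,2}(\X)$. By \eqref{E|contraction}, $\int|\nabla P_tu_n|\,d\m\leq\int\lip(u_n)\,d\m$, and the second inequality follows. Finally, if $|\varphi|\leq1$, then \eqref{E|regularization} gives
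\[
\int_\X\varphi\,(u_n-P_tu_n)\,d\m=\int_0^t\int_\X\nabla P_s\varphi\cdot\nabla u_n\,d\m\,ds\leq\sqrt{2t}\int_\X\lip(u_n)\,d\m.
\]
We let $n\to\infty$ and take the supremum over $\varphi$.
\end{proof}

\section{Heat flow contraction and consecutive eigenvalues in \texorpdfstring{$\RCD(K,\infty)$}{RCD(K,infinity)} spaces}

This section contains the proof of Theorem \ref{T1}. We assume that the spectrum is discrete, and we fix a non-zero real function $f$ with $-\Delta f=\lambda f$ and $\lambda>0$. Since $f$ may be unbounded, we begin by checking that $f^2$ lies in the domain of the Laplacian.

\begin{lemma}\label{L|square}
The functions $f$ and $|\nabla f|$ belong to $\sL^4(\X)$. Moreover, $f^2$ belongs to the domain of $\Delta$, and
\begin{equation}\label{E|square}
-\Delta(f^2)=2\lambda f^2-2|\nabla f|^2,\qquad\En(f^2)=\tfrac43\lambda\|f^2\|_2^2.
\end{equation}
\end{lemma}
\begin{proof}
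By compactness of the embedding $\W^{1,2}(\X)\subset\sL^2(\X)$ and Ehrling's lemma, there is $A>0$ such that
\[
\|u\|_2^2\leq\frac3{8\lambda}\En(u)+A\|u\|_1^2\qquad\text{for every }u\in\W^{1,2}(\X).
\]
Let $u_n:=|f|(|f|\wedge n)$ and $v_n:=f(|f|\wedge n)^2$. Both are Lipschitz functions of $f$, and the chain rule gives $|\nabla u_n|^2\leq\frac43\nabla f\cdot\nabla v_n$. Hence
\[
\En(u_n)\leq\tfrac43\lambda\int_\X fv_n\,d\m=\tfrac43\lambda\|u_n\|_2^2,
\]
and so $\|u_n\|_2^2\leq2A\|u_n\|_1^2\leq2A\|f\|_2^4$. Thus the sequence $u_n$ is bounded in $\W^{1,2}(\X)$. As it increases to $f^2$, we obtain $f^2\in\W^{1,2}(\X)$. Since $P_1f=e^{-\lambda}f$, estimate \eqref{E|regularization} bounds $|\nabla f|^2$ by a multiple of $P_1(f^2)$, which is in $\sL^2(\X)$.

For every bounded Lipschitz function $\varphi$, the Leibniz rule gives
\[
\int_\X\nabla(f^2)\cdot\nabla\varphi\,d\m=2\int_\X\big(\nabla f\cdot\nabla(f\varphi)-\varphi|\nabla f|^2\big)\,d\m=\int_\X\big(2\lambda f^2-2|\nabla f|^2\big)\varphi\,d\m.
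\]
By density this extends to every $\varphi\in\W^{1,2}(\X)$, which proves the first identity. The choice $\varphi=f^2$ gives $\En(f^2)=2\lambda\|f^2\|_2^2-\frac12\En(f^2)$, which is the second one.
\end{proof}

The contraction estimate shows that $|\nabla f|^2$ satisfies a one-sided version of the last identity.

\begin{proposition}\label{P|quartic}
We have $|\nabla f|^2\in\W^{1,2}(\X)$ and
\[
\En(|\nabla f|^2)\leq\tfrac43(\lambda-K)\int_\X|\nabla f|^4\,d\m.
\]
In particular, $\lambda\geq K$.
\end{proposition}
\begin{proof}
Set $g:=|\nabla f|\in\sL^4(\X)$. Since $P_tf=e^{-\lambda t}f$, estimate \eqref{E|contraction} reads $P_tg\geq e^{-(\lambda-K)t}g$. Integrating against the weight $g^3$, we find
\[
\int_\X g^3(g-P_tg)\,d\m\leq\big(1-e^{-(\lambda-K)t}\big)\int_\X g^4\,d\m.
\]
Because $p_t$ is a symmetric Markov kernel, the left hand side equals
\[
\frac12\iint\big(g^3(x)-g^3(y)\big)\big(g(x)-g(y)\big)p_t(x,y)\,d\m(x)\,d\m(y).
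\]
As in the Stroock--Varopoulos inequality, we now use that
\[
(a^3-b^3)(a-b)=\tfrac34(a^2-b^2)^2+\tfrac14(a-b)^4\geq\tfrac34(a^2-b^2)^2.
\]
Dividing by $t$ and applying \eqref{E|energy} to $g^2$ gives the statement.
\end{proof}

We can now locate a further eigenvalue above $\lambda$.

\begin{thm}\label{T|window}
The spectrum of $-\Delta$ meets the interval $[\Lambda_-,\Lambda_+]$, where
\[
\Lambda_\pm:=\tfrac23\Big(4\lambda-K\pm\sqrt{(4\lambda-K)(\lambda-K)}\Big).
\]
Moreover, $\lambda<\Lambda_-\leq\Lambda_+\leq4\lambda-\frac32K$.
\end{thm}
\begin{proof}
Consider the spectral measure of $f^2$, that is,
\[
\nu:=\sum_{i\geq0}\Big(\int_\X f^2f_i\,d\m\Big)^2\delta_{\lambda_i}.
\]
The second identity in \eqref{E|square} says that
\begin{equation}\label{E|moment1}
\int(3x-4\lambda)\,d\nu(x)=0.
\end{equation}
By the first identity, $|\nabla f|^2=\lambda f^2+\frac12\Delta(f^2)$, so the spectral measure of $|\nabla f|^2$ is $\frac14(x-2\lambda)^2\nu$. Proposition \ref{P|quartic} therefore says that $\nu$ has finite third moment and that
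\begin{equation}\label{E|moment3}
\int(x-2\lambda)^2\big(3x-4(\lambda-K)\big)\,d\nu(x)\leq0.
\end{equation}
Subtracting $4\lambda(\lambda-K)$ times \eqref{E|moment1} from \eqref{E|moment3}, we obtain
\begin{equation}\label{E|cubic}
\int x\,q(x)\,d\nu(x)\leq0,\qquad q(x):=3x^2-4(4\lambda-K)(x-\lambda).
\end{equation}
The roots of $q$ are $\Lambda_\pm$, and they are real because $\lambda\geq K$. Suppose that $[\Lambda_-,\Lambda_+]$ contains no eigenvalue. Then $xq(x)>0$ at every positive eigenvalue, so \eqref{E|cubic} forces $\nu$ to be concentrated at $0$. Since $\nu\neq0$, this contradicts \eqref{E|moment1}.

The polynomial $q$ is positive on $(-\infty,\lambda]$, hence $\Lambda_->\lambda$. The upper bound on $\Lambda_+$ follows from
\[
\sqrt{(4\lambda-K)(\lambda-K)}\leq\tfrac14(4\lambda-K)+(\lambda-K)=2\lambda-\tfrac54K.\qedhere
\]
\end{proof}

\begin{mainthm}{1}
Let $(\X,\sd,\m)$ be an $\RCD(K,\infty)$ space with discrete spectrum. Then, for every $k\geq1$,
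\[
\lambda_{k+1}\leq 4\lambda_k-\tfrac32K.
\]
If $K=0$ and equality holds, then $\lambda_kf^2+|\nabla f|^2$ is constant for every eigenfunction $f$ with eigenvalue $\lambda_k$.
\end{mainthm}
\begin{proof}
Theorem \ref{T|window} with $\lambda=\lambda_k$ gives an eigenvalue in $(\lambda_k,4\lambda_k-\frac32K]$. This eigenvalue is at least $\lambda_{k+1}$, which proves the inequality.

Suppose that $K=0$ and $\lambda_{k+1}=4\lambda$. Then $(\lambda,4\lambda)$ contains no eigenvalue. Hence $xq(x)=x(3x-4\lambda)(x-4\lambda)$ is positive at every eigenvalue other than $0$ and $4\lambda$, and by \eqref{E|cubic} the measure $\nu$ is concentrated on $\{0,4\lambda\}$. In other words, $f^2=c+\varphi$ with $c\in\R$ and $-\Delta\varphi=4\lambda\varphi$. By \eqref{E|square},
\[
\lambda f^2+|\nabla f|^2=2\lambda f^2+\tfrac12\Delta(f^2)=2\lambda c.\qedhere
\]
\end{proof}

The spaces in the Corollary are compact $\RCD(0,\infty)$ spaces with discrete spectrum, once the measure is normalized and the domain is replaced by its closure. The Corollary thus follows from Theorem \ref{T1} and Example \ref{Ex|sharp}.

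\section{Ratios with arbitrary indices in \texorpdfstring{$\RCD(0,\infty)$}{RCD(0,infinity)} spaces}

Here we prove Theorems \ref{T2} and \ref{T3}. In the whole section $(\X,\sd,\m)$ is an $\RCD(0,\infty)$ space with discrete spectrum.

Three auxiliary results are needed for Theorem \ref{T2}. The first one builds disjoint functions out of eigenfunctions. As in \cite{LOT}, we localize in the angular variable of the map $(f_1,\dots,f_l)$. In place of random partitions, we use tensor powers of this map, in the spirit of Welch's bound \cite{Wel}, to show that small angular balls carry a definite amount of mass.

\begin{proposition}\label{P|localization}
There are universal constants $R,C_1\geq1$ and $c_1\in(0,1)$ with the following property. Let $\lambda>0$ be such that $l:=\sN(\lambda)\geq1$ and $\sN(R\lambda)\leq\sqrt R\,l$. Then there are at least $\max\{2,c_1l\}$ pairwise disjoint, non-negative and non-zero functions in $\W^{1,2}(\X)$ with $\Ray\leq C_1\lambda$.
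\end{proposition}
\begin{proof}
Fix an integer $j\geq2$ so large that, setting $R:=2j$ and $a:=1/(32\sqrt R)$, we have
\begin{equation}\label{E|choice}
\cos^{R-2}(\pi/12)\leq2a.
\end{equation}
Let $F:=(f_1,\dots,f_l)$, so that $\int|F|^2\,d\m=l$ and $\En(F)\leq\lambda l$. We endow the set of lines through the origin of $\R^l$ with the distance given by the angle $\angle\in[0,\pi/2]$, and we denote its open balls by $B_r(\xi)$. Let $\sigma$ be the image of $|F|^2\m$ under the map $x\mapsto\R F(x)$, defined where $F\neq0$. The total mass of $\sigma$ is $l$. Since $\int(e\cdot F)^2\,d\m=1$ for every unit vector $e$, every line $\xi$ satisfies
\begin{equation}\label{E|isotropy}
\int\cos^2\angle(\xi,\zeta)\,d\sigma(\zeta)=1,\qquad\text{and hence}\qquad\sigma(B_{\pi/3}(\xi))\leq4.
\end{equation}

We claim that
\begin{equation}\label{E|balls}
\int\sigma(B_{\pi/12}(\xi))\,d\sigma(\xi)\geq2al.
\end{equation}
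Define $T(z):=z^{\otimes j}/|z|^{j-1}$ for $z\in\R^l\setminus\{0\}$, and $T(0):=0$. If $z\cdot z'=c|z||z'|$ with $c\in[-1,1]$, then $1-c^j\leq j(1-c)$, so that
\[
|T(z)-T(z')|^2=(|z|-|z'|)^2+2|z||z'|(1-c^j)\leq j|z-z'|^2.
\]
By \eqref{E|composition}, the map $G:=T\circ F$ satisfies $\int|G|^2\,d\m=l$ and $\En(G)\leq R\lambda l/2$. The eigenvalues larger than $R\lambda$ therefore carry at most half of $\int|G|^2\,d\m$. In terms of the kernel $\Pi(x,y):=\sum_{\lambda_i\leq R\lambda}f_i(x)f_i(y)$, this means that
\[
\iint\Pi(x,y)\,G(x)\cdot G(y)\,d\m(x)\,d\m(y)\geq\frac l2.
\]
Moreover, $\iint\Pi^2\,d\m\,d\m=1+\sN(R\lambda)\leq2\sqrt R\,l$. By the Cauchy--Schwarz inequality,
\[
\iint\cos^R\angle(\xi,\zeta)\,d\sigma(\xi)\,d\sigma(\zeta)=\iint\big(G(x)\cdot G(y)\big)^2\,d\m(x)\,d\m(y)\geq\frac l{8\sqrt R}=4al.
\]
By \eqref{E|choice} and \eqref{E|isotropy}, the pairs with $\angle(\xi,\zeta)\geq\pi/12$ contribute at most $2al$ to the left hand side. This proves \eqref{E|balls}.

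Let $H:=\{\xi:\sigma(B_{\pi/12}(\xi))\geq a\}$. From \eqref{E|isotropy} and \eqref{E|balls} we get $4\sigma(H)+al\geq2al$, that is, $\sigma(H)\geq al/4$. Choose a maximal family $\xi_1,\dots,\xi_n\in H$ with mutual angles at least $\pi/3$. The balls $B_{\pi/3}(\xi_i)$ cover $H$, so \eqref{E|isotropy} gives $n\geq al/16$. Let $e_i$ be a unit vector spanning $\xi_i$, and set
\[
\chi_i(z):=\big(|z\cdot e_i|-\cos(\pi/6)|z|\big)^+,\qquad g_i:=\chi_i\circ F.
\]
Each $\chi_i$ is $2$-Lipschitz. The balls $B_{\pi/6}(\xi_i)$ are disjoint, so at each point at most one $\chi_i$ is non-zero. Hence the $g_i$ are pairwise disjoint and the map $(\chi_1,\dots,\chi_n)$ is $\sqrt8$-Lipschitz. By \eqref{E|composition}, $\sum_i\En(g_i)\leq8\lambda l$. Consequently, at least $n/2$ indices satisfy
\[
\En(g_i)\leq16\lambda l/n\leq256\lambda/a.
\]
On the other hand, for every $i$,
\[
\|g_i\|_2^2\geq\big(\cos(\pi/12)-\cos(\pi/6)\big)^2\sigma(B_{\pi/12}(\xi_i))\geq a/121.
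\]
We have thus found at least $c_1l$ functions as in the statement, with $c_1:=a/32$ and $C_1:=256\cdot121/a^2$. If $c_1l<2$, we take instead the positive and negative parts of $f_1$, for which $\Ray=\lambda_1\leq\lambda$.
\end{proof}

The second result is a counting form of Buser's inequality, proved by the method of \cite{Led94} (compare \cite{F13,Liu}).

\begin{lemma}\label{L|Buser}
Let $h>0$, and let $E_1,\dots,E_b$ be disjoint sets of positive measure with $\sP(E_i)\leq h\,\m(E_i)$. Then $b\leq\frac43\big(1+\sN(81h^2)\big)$.
\end{lemma}
\begin{proof}
Let $u_i:=1_{E_i}/\sqrt{\m(E_i)}$ and $t:=1/(81h^2)$. Denote by $Q$ the orthogonal projection onto the span of the eigenfunctions with eigenvalue at most $1/t$. By the spectral theorem and Lemma \ref{L|sets},
\[
(1-e^{-1})\|u_i-Qu_i\|_2^2\leq\int_\X u_i(u_i-P_tu_i)\,d\m\leq\sqrt{2t}\,h=\frac{\sqrt2}9.
\]
Since $\sqrt2/9<(1-e^{-1})/4$, we get $\|Qu_i\|_2^2\geq3/4$. The $u_i$ are orthonormal, so $\sum_i\|Qu_i\|_2^2$ is at most the rank of $Q$, which is $1+\sN(81h^2)$.
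\end{proof}

The third result is the slicing argument behind the improved Cheeger inequality of \cite{KLLOT}, which was adapted to manifolds in \cite{Liu}. We prove it in the local form that we need.

\begin{lemma}\label{L|slicing}
Let $h,\mu>0$, and let $g\in\W^{1,2}(\X)$ be non-negative and non-zero with $\Ray(g)\leq\mu$. Assume that $\sP(\{g>s\})\geq h\,\m(\{g>s\})$ for every $s>0$. Then, for every integer $M\geq1$, there are $M$ pairwise disjoint non-zero functions which vanish on $\{g=0\}$ and satisfy $\Ray\leq256M^2\mu^2/h^2$.
\end{lemma}
\begin{proof}
We normalize $\|g\|_2=1$, and we set $\alpha:=h^2/(256M^3\mu)$ and $s_0:=0$. Suppose that $s_{i-1}$ has been defined. If $\|(g-s_{i-1})^+\|_2^2\leq\alpha$, we stop. Otherwise, by continuity, there is $s_i>s_{i-1}$ such that
\[
g_i:=\big(\min\{g-s_{i-1},\,s_i-g\}\big)^+\qquad\text{satisfies}\qquad\|g_i\|_2^2=\alpha.
\]
The $g_i$ are pairwise disjoint and $\sum_i\En(g_i)\leq\mu$. If the construction reaches $s_{2M}$, then at least $M$ of the functions $g_1,\dots,g_{2M}$ have energy at most $\mu/M$. For these, $\Ray\leq\mu/(M\alpha)$, as required.

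Suppose instead that the construction stops at $s_q$ with $q<2M$. For $s\geq0$, let $\eta(s)$ be the distance of $s$ from $\{s_0,\dots,s_q\}$. Then $\|\eta(g)\|_2^2\leq2M\alpha$. The points $s_i$ divide any interval $[0,r]$ into at most $2M$ pieces, and the integral of $\eta$ over a piece of length $d$ is at least $d^2/4$. By the Cauchy--Schwarz inequality, $\int_0^r\eta\,ds\geq r^2/(8M)$. Using Fubini's theorem and \eqref{E|coarea}, we obtain
\[
\frac h{8M}\leq h\int_0^\infty\eta(s)\,\m(\{g>s\})\,ds\leq\int_\X\eta(g)|\nabla g|\,d\m\leq\sqrt{2M\alpha\mu}=\frac h{\sqrt{128}\,M},
\]
which is impossible.
\end{proof}

\begin{mainthm}{2}
There is a universal constant $C$ such that, on every $\RCD(0,\infty)$ space with discrete spectrum,
\[
\lambda_k\leq C\Big(\frac kl\Big)^2\lambda_l\qquad\text{for all }k\geq l\geq1.
\]
\end{mainthm}
\begin{proof}
It is enough to find a universal $c\in(0,1]$ such that
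\begin{equation}\label{E|counting}
\frac{\sN(\Lambda)}{\sqrt\Lambda}\geq c\sup_{0<s\leq\Lambda}\frac{\sN(s)}{\sqrt s}\qquad\text{for every }\Lambda\geq\lambda_1.
\end{equation}
Indeed, the choice $s=\lambda_l$ and $\Lambda=c^{-2}(k/l)^2\lambda_l$ then gives $\sN(\Lambda)\geq k$, that is, $\lambda_k\leq\Lambda$.

Fix $\Lambda\geq\lambda_1$. The supremum in \eqref{E|counting} is attained at an eigenvalue $\lambda\in(0,\Lambda]$. From now on we write $l:=\sN(\lambda)\geq1$, so that
\begin{equation}\label{E|extremal}
\sN(s)\leq l\sqrt{s/\lambda}\qquad\text{for every }s\in(0,\Lambda].
\end{equation}
With the constants of Proposition \ref{P|localization}, we set
\[
\varepsilon:=c_1/72,\qquad C_2:=256C_1^2/\varepsilon^2,\qquad R_0:=\max\{R,4C_2\}.
\]
If $\Lambda\leq R_0\lambda$, then \eqref{E|counting} holds with $c=R_0^{-1/2}$, because $\sN$ is non-decreasing. We may therefore assume that $\Lambda>R_0\lambda$.

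By \eqref{E|extremal}, Proposition \ref{P|localization} applies. It provides $n\geq\max\{2,c_1l\}$ pairwise disjoint functions $g_i\geq0$ with $\Ray(g_i)\leq C_1\lambda$. We call the index $i$ \emph{bad} if
\[
\sP(\{g_i>s\})<\varepsilon\sqrt\lambda\,\m(\{g_i>s\})\qquad\text{for some }s>0,
\]
and \emph{good} otherwise. Such superlevel sets have positive measure, and they are disjoint up to null sets for different indices. By Lemma \ref{L|Buser} and \eqref{E|extremal}, the number of bad indices is at most
\[
\tfrac43\big(1+\sN(81\varepsilon^2\lambda)\big)\leq\tfrac43+12\varepsilon l.
\]
Since $n\geq2$, the number $n'$ of good indices satisfies
\[
n'\geq n-\tfrac43-12\varepsilon l\geq\tfrac13n-\tfrac16c_1l\geq\tfrac16c_1l>0.
\]

Let $M:=\lfloor\sqrt{\Lambda/(C_2\lambda)}\rfloor\geq2$. For every good index we apply Lemma \ref{L|slicing} to $g_i$, with $\mu=C_1\lambda$ and $h=\varepsilon\sqrt\lambda$. Altogether we obtain $Mn'\geq2$ pairwise disjoint non-zero functions with $\Ray\leq C_2M^2\lambda\leq\Lambda$. By \eqref{E|minmax},
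\[
\sN(\Lambda)\geq Mn'-1\geq\frac{Mn'}2\geq\frac{c_1}{24\sqrt{C_2}}\,l\sqrt{\Lambda/\lambda},
\]
which proves \eqref{E|counting}.
\end{proof}

For the isoperimetric constants the disjoint regions are given by the definition, and the slices are cut along level sets of the heat flow.

\begin{mainthm}{3}
On every $\RCD(0,\infty)$ space with discrete spectrum,
\[
h_k\leq 2^{18}\,\frac kl\,h_l\qquad\text{for all }k\geq l\geq1.
\]
\end{mainthm}
\begin{proof}
Fix $k$. It suffices to treat an index $l\in\{1,\dots,k\}$ which minimizes $h_l/l$, and we may assume that $h_l<+\infty$. Lemma \ref{L|Buser} with $b=2$ shows that $h_l\geq h_1\geq\sqrt{\lambda_1}/9>0$. Set $h:=2h_l$ and choose disjoint sets $E_0,\dots,E_l$ of positive measure with $\sP(E_i)\leq h\,\m(E_i)$. Define $t$ by $\sqrt{2t}=1/(8h)$, and let $u_i:=P_t1_{E_i}$. Lemma \ref{L|sets} gives
\begin{equation}\label{E|ui}
|\nabla u_i|\leq8h,\qquad\int_\X|\nabla u_i|\,d\m\leq h\,\m(E_i),\qquad\|u_i-1_{E_i}\|_1\leq\tfrac18\m(E_i).
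\end{equation}
The last inequality implies that $\m(\{u_i>s\})\geq\m(E_i)/2$ for $s\leq3/4$. Since $\sum_iu_i\leq1$, the sets $\{u_i>1/2\}$ are disjoint.

We call the index $i$ \emph{bad} if $\sP(\{u_i>s\})<\frac h4\m(\{u_i>s\})$ for some $s\in(1/2,3/4)$, and \emph{good} otherwise. If there are $b\geq2$ bad indices, the choice of $l$ gives
\[
\frac{b-1}l\,h_l\leq h_{b-1}<\frac h4=\frac{h_l}2.
\]
Thus in every case $b<1+l/2$, and there are more than $l/2$ good indices.

Let $i$ be good. For every interval $J\subset(1/2,3/4)$, inequalities \eqref{E|coarea} and \eqref{E|ui} yield
\begin{equation}\label{E|thickness}
\m(\{u_i\in J\})\geq\frac1{8h}\int_J\sP(\{u_i>s\})\,ds\geq\frac{|J|}{64}\,\m(E_i).
\end{equation}
Let $M:=\lceil2k/l\rceil\leq3k/l$. We divide $(1/2,3/4)$ into $6M$ intervals of length $1/(24M)$, and we group them into $2M$ consecutive triples. In the first and in the last interval of each triple we pick levels $s$ and $s'$ at which $\sP(\{u_i>\cdot\})$ does not exceed its mean over that interval. To the triple we associate the slice $\{s<u_i\leq s'\}$.

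These $2M$ slices are disjoint. By \eqref{E|coarea} and \eqref{E|ui}, their perimeters add up to at most $24Mh\,\m(E_i)$, so at least $M$ of them have perimeter at most $24h\,\m(E_i)$. Applying \eqref{E|thickness} to the middle interval of the triple, we see that each slice has measure at least $\m(E_i)/(1536M)$.

Letting $i$ range over the good indices, we obtain more than $Ml/2\geq k$ disjoint sets. Therefore
\[
h_k\leq24\cdot1536\,Mh\leq221184\,\frac kl\,h_l\leq2^{18}\,\frac kl\,h_l.\qedhere
\]
\end{proof}

\appendix
\section{Appendix}

We first check that the results above are sharp, and then we apply Theorem \ref{T1} to the equality case for convex domains.

\begin{example}\label{Ex|sharp}
On $[0,1]$ we have $\lambda_k=\pi^2k^2$ and $h_k=2k$. Hence the powers of $k/l$ in Theorems \ref{T2} and \ref{T3} cannot be lowered.

The box $(0,1)\times(0,1/2)^{n-1}$ satisfies $\lambda_2=4\lambda_1$. The product of the unit circle with a sufficiently small flat torus satisfies $\lambda_2=1$ and $\lambda_3=4$. Thus the constant $4$ is attained in every dimension, both by convex domains and by closed manifolds.

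The standard Gaussian measure on $\R^k$ gives an $\RCD(1,\infty)$ space with $\lambda_k=1$ and $\lambda_{k+1}=2$. Here the interval in Theorem \ref{T|window} reduces to the point $2$. This example also shows that no dimension-free bound on $\lambda_{k+1}/\lambda_k$ can tend to $1$ as $k\to\infty$.
\end{example}

\begin{thm}
Let $n\geq2$, let $\Omega\subset\R^n$ be a bounded open convex set and let $k\geq1$. The Neumann eigenvalues of $\Omega$ satisfy $\lambda_{k+1}=4\lambda_k$ if and only if $k=1$ and $\Omega$ is congruent to a cylinder $(0,L)\times\Omega'$ with $\lambda_1(\Omega')\geq4\pi^2/L^2$.
\end{thm}
\begin{proof}
The eigenvalues of $(0,L)\times\Omega'$ are the numbers $i^2\pi^2/L^2+\lambda_m(\Omega')$ with $i,m\geq0$. This shows that the condition is sufficient.

Conversely, assume that equality holds, and rescale so that $\lambda_k=1$. By Theorem \ref{T1}, a suitably normalized eigenfunction satisfies $f^2+|\nabla f|^2=1$. On the non-empty open set $\{|f|<1\}$, the function $\theta:=\arccos f$ then satisfies $|\nabla\theta|=1$ and $\Delta\theta=0$. Hence
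\[
|\mathsf{Hess}\,\theta|^2=\tfrac12\Delta|\nabla\theta|^2=0.
\]
Since $f$ is analytic, after a rigid motion we have $f=\cos x_1$ in the whole of $\Omega$.

By the Neumann condition, the first component of the outer normal vanishes at almost every boundary point with $x_1\notin\pi\mathbb{Z}$. Therefore $1_\Omega$ does not depend on $x_1$ in each slab $\{i\pi<x_1<(i+1)\pi\}$. The non-empty sections of an open convex set vary continuously. So, up to a translation, $\Omega=(0,j\pi)\times\Omega'$ for some integer $j\geq1$.

Recall that $(1,4)$ contains no eigenvalue of $\Omega$. Since $(j+1)^2/j^2$ is an eigenvalue, we get $j=1$. Since $1+\lambda_1(\Omega')$ is an eigenvalue, we get $\lambda_1(\Omega')\geq3$. As $\lambda_1(\Omega')$ is itself an eigenvalue of $\Omega$, it follows that $\lambda_1(\Omega')\geq4$. Thus $1$ is the first positive eigenvalue of $\Omega$ and it is simple, so that $k=1$.
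\end{proof}

\begin{thebibliography}{99}
\bibitem{ADM} L. Ambrosio, S. Di Marino, \emph{Equivalent definitions of BV space and of total variation on metric measure spaces}, J. Funct. Anal. 266 (2014).
\bibitem{AGS14} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Metric measure spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J. 163 (2014).
\bibitem{AGS15} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Bakry--\'Emery curvature-dimension condition and Riemannian Ricci curvature bounds}, Ann. Probab. 43 (2015).
\bibitem{AH} P. R. S. Antunes, A. Henrot, \emph{On the range of the first two Dirichlet and Neumann eigenvalues of the Laplacian}, Proc. R. Soc. A 467 (2011).
\bibitem{AB89} M. S. Ashbaugh, R. D. Benguria, \emph{Optimal bounds for ratios of eigenvalues of one-dimensional Schr\"odinger operators with Dirichlet boundary conditions and positive potentials}, Comm. Math. Phys. 124 (1989).
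\bibitem{AB93} M. S. Ashbaugh, R. D. Benguria, \emph{Universal bounds for the low eigenvalues of Neumann Laplacians in $N$ dimensions}, SIAM J. Math. Anal. 24 (1993).
\bibitem{BH19} J. Bonifacio, K. Hinterbichler, \emph{Unitarization from geometry}, J. High Energy Phys. (2019).
\bibitem{BH20} J. Bonifacio, K. Hinterbichler, \emph{Bootstrap bounds on closed Einstein manifolds}, J. High Energy Phys. (2020).
\bibitem{Cuc} A. Cucinotta, \emph{Convergence of the area functional on spaces with lower Ricci bounds and applications}, arXiv:2405.11938.
\bibitem{DDMT} G. B. De Luca, N. De Ponti, A. Mondino, A. Tomasiello, \emph{Cheeger bounds on spin-two fields}, J. High Energy Phys. (2021).
\bibitem{F13} K. Funano, \emph{Eigenvalues of Laplacian and multi-way isoperimetric constants on weighted Riemannian manifolds}, arXiv:1307.3919.
\bibitem{F24} K. Funano, \emph{A universal inequality for Neumann eigenvalues of the Laplacian on a convex domain in Euclidean space}, Canad. Math. Bull. 67 (2024).
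\bibitem{FS} K. Funano, T. Shioya, \emph{Concentration, Ricci curvature, and eigenvalues of Laplacian}, Geom. Funct. Anal. 23 (2013).
\bibitem{GH} N. Gigli, B.-X. Han, \emph{Independence on $p$ of weak upper gradients on RCD spaces}, J. Funct. Anal. 271 (2016).
\bibitem{KLLOT} T. C. Kwok, L. C. Lau, Y. T. Lee, S. Oveis Gharan, L. Trevisan, \emph{Improved Cheeger's inequality: analysis of spectral partitioning algorithms through higher order spectral gap}, Proceedings of STOC (2013).
\bibitem{Led94} M. Ledoux, \emph{A simple analytic proof of an inequality by P. Buser}, Proc. Amer. Math. Soc. 121 (1994).
\bibitem{Led12} M. Ledoux, \emph{Chaos of a Markov operator and the fourth moment condition}, Ann. Probab. 40 (2012).
\bibitem{LOT} J. R. Lee, S. Oveis Gharan, L. Trevisan, \emph{Multiway spectral partitioning and higher-order Cheeger inequalities}, J. ACM 61 (2014).
\bibitem{Liu} S. Liu, \emph{An optimal dimension-free upper bound for eigenvalue ratios}, arXiv:1405.2213.
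\bibitem{Mir} M. Miranda Jr., \emph{Functions of bounded variation on ``good'' metric spaces}, J. Math. Pures Appl. 82 (2003).
\bibitem{PPW} L. E. Payne, G. P\'olya, H. F. Weinberger, \emph{On the ratio of consecutive eigenvalues}, J. Math. and Phys. 35 (1956).
\bibitem{Sav} G. Savar\'e, \emph{Self-improvement of the Bakry--\'Emery condition and Wasserstein contraction of the heat flow in $RCD(K,\infty)$ metric measure spaces}, Discrete Contin. Dyn. Syst. 34 (2014).
\bibitem{TZ} Q. Tang, H. Zhang, \emph{Sharp ratios for low-index Neumann eigenvalues on convex domains}, preprint (2026). Cited from memory; details not verified.
\bibitem{Wel} L. R. Welch, \emph{Lower bounds on the maximum cross correlation of signals}, IEEE Trans. Inform. Theory 20 (1974).
\end{thebibliography}

\end{document}
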